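\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ob}{\overline{\mathcal{O}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RcHom}{R\mathcal{H}om}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\id}{\mathrm{id}}
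\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\et}{\mathrm{\acute{e}t}}

\begin{document}

\title[Duality with $p$-torsion coefficients]{Poincar\'e duality with $p$-torsion coefficients for non-proper $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poincar\'e duality with $\Z/p^r$-coefficients for all smooth partially proper $p$-adic analytic spaces. Over an algebraically closed field, it is a duality between v-sheaves. Over a finite extension of $\Q_p$, it is a Verdier duality for all sheaves on the Berkovich \'etale site, and it implies that the cohomology of local systems is profinite.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a prime $p$ and an integer $r\geq 1$, and set $\Lambda=\Z/p^r$.

Let $C$ be a complete algebraically closed extension of $\Q_p$, and let $X$ be a smooth partially proper rigid space of pure dimension $d$ over $C$. If $n$ is prime to $p$, Berkovich \cite[\S 7.3]{Ber93} and Huber \cite{Hub96} have shown that $H^i(X,\Z/n(d))$ is the dual of $H^{2d-i}_c(X,\Z/n)$. For $n=p$, this remains true when $X$ is proper, by work of Gabber, Zavyalov \cite{Zav21} and Mann \cite{Man22}. It already fails for the open unit disc $\mathbb{D}_C$. Indeed, the Kummer class of $1+z$ is a non-zero element of $H^1(\mathbb{D}_C,\mu_p)$. On the other hand $H^1_c(\mathbb{D}_C,\F_p)=0$, because a torsor which is trivial near the boundary extends to the projective line.

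A similar difficulty arises for the flat cohomology of $\mu_p$ in characteristic $p$. Milne \cite{Mil76} resolved it by regarding cohomology as a sheaf on the perfect site of the base field: the missing classes are then accounted for by Ext-sheaves, which had been computed by Breen \cite{Bre81}. Colmez, Gilles and Nizio\l{} \cite{CGN23} conjectured a duality of this kind for the pro-\'etale $\Q_p$-cohomology of Stein spaces over $C$, with the v-site in place of the perfect site. They also conjectured an ordinary duality, in dimension $2d+2$, over finite extensions of $\Q_p$. The purpose of this text is to solve both problems for torsion coefficients.

For $f\colon X\to \Spa(C)$ as above and a local system $L$ of finite $\Lambda$-modules on $X$, we write $Rf_\ast L$ and $Rf_!L$ for the complexes of v-sheaves which send an affinoid perfectoid space $S$ over $C$ to $R\Gamma(X_S,L)$ and $R\Gamma_c(X_S,L)$, cf.\ Definition \ref{def-shriek}. We set $L^\vee=\mathcal{H}om(L,\Lambda)$.

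\begin{theorem}
\label{thm-geometric}
There is a unique morphism $\tr\colon Rf_!\Lambda(d)[2d]\to \Lambda$ which induces Berkovich's trace on $H^{2d}_c(X,\Lambda(d))$. For each local system $L$ of finite $\Lambda$-modules on $X$, the cup product and $\tr$ define an isomorphism of complexes of v-sheaves
\[
Rf_\ast L^\vee(d)[2d]\cong \RcHom_\Lambda(Rf_!L,\Lambda).
\]
\end{theorem}

Over a finite extension of $\Q_p$ no v-sheaves are needed in the statement, and the coefficients can be arbitrary.

\begin{theorem}
\label{thm-arithmetic}
Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth partially proper rigid space of pure dimension $d$ over $K$, seen as a Berkovich space.
\begin{enumerate}
\item For each \'etale sheaf of $\Lambda$-modules $\cF$ on $X$ and each $i$, the trace pairing gives an isomorphism
\[
\Ext^i_{X}(\cF,\Lambda(d+1))\cong \Hom(H^{2d+2-i}_c(X,\cF),\Lambda).
\]
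\item If $L$ is a local system of finite $\Lambda$-modules and $Q\subset X$ is compact, then $H^i(X,L)\to H^i(Q,L)$ has finite image. The kernels of these maps make $H^i(X,L)$ a profinite group, whose Pontryagin dual is $H^{2d+2-i}_c(X,L^\vee(d+1))$.
\end{enumerate}
\end{theorem}

Let us compare these statements with earlier work. For torsion coefficients, Li, Reinecke and Zavyalov \cite{LRZ24} treat Zariski-constructible sheaves and proper morphisms, and hence Zariski open subsets of proper spaces. Pignon-Ywanne \cite{PY25} treats partially proper spaces whose compactly supported cohomology satisfies a primitive comparison theorem, with applications to period domains. In these cases the naive duality holds, so they do not include the open disc. For the coefficients $\Q_p(j)$, the geometric conjecture of \cite{CGN23} was proved by Colmez, Gilles and Nizio\l{} \cite{CGN24} and by Ansch\"utz, Le Bras and Mann \cite{ALM24}. The arithmetic conjecture was proved in \cite{CGN23} for curves and by Z.~Li \cite{Li24} in general. For $\Q_p$-local systems, see also \cite{LNRZ26}.

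The closest work is \cite{ALM24}. It constructs a $\Z_p$-linear six functor formalism of solid quasi-coherent sheaves, in which smooth morphisms and $\Spd(\Q_p)/\varphi^\Z\to\Spd(\F_p)$ are cohomologically smooth. This gives geometric and arithmetic dualities, also integrally, for the functors of that formalism. The translation into a duality of v-sheaves is made there for $\Q_p$-cohomology, over the completed algebraic closure of a discretely valued field, using comparison theorems of rational $p$-adic Hodge theory. Theorem \ref{thm-arithmetic} might also be accessible from that formalism, after comparing it with Berkovich's compactly supported cohomology, but we know of no reference for it. Our proofs use neither this formalism nor these comparison theorems.

Both theorems are proved with the class of the diagonal, an argument which requires a K\"unneth formula. Over $C$, the K\"unneth formula fails for $\F_p$ but holds for $\cO^+/p$. This yields an $\cO^+/p$-linear duality, which is in substance Mann's. We pass from it to $\F_p$ using the computation of $\RcHom(\cO^+,\F_p)$ on the v-site by Ansch\"utz and Le Bras \cite{AL21}. Over $K$, we replace the self-product of $X$ by $(X^\diamond\times X^\diamond)/\varphi_1^\Z$, where the product is taken over $\F_p$. For this product, the K\"unneth formula holds with $\F_p$-coefficients. The diagonal has codimension $d+1$ in it, and the additional normal direction comes from the Fargues-Fontaine curve.

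The last section discusses three examples.
\begin{itemize}
\item The open unit disc shows how the two theorems differ.
\item For affinoid spaces, possibly singular, we describe the Pontryagin dual of the cohomology.
\item For the Drinfeld tower in any dimension, the arithmetic mod $p^r$ cohomology is dual to a smooth representation.
\end{itemize}

\subsection*{Notations and conventions}

Let $k$ be a complete non-archimedean extension of $\Q_p$. A \textit{smooth space} over $k$ is a separated $k$-analytic space of pure dimension which is smooth in the sense of \cite[\S 3.5]{Ber93}, and so has no boundary. These correspond to the smooth partially proper rigid spaces. The underlying topological space $|X|$ is locally compact, Hausdorff and locally connected, and its dimension is locally at most $\dim X$ \cite[\S 3.2]{Ber90}.

We write $X_\et$ for Berkovich's \'etale site, $X^\diamond$ for the associated diamond, and $\rho\colon X^\diamond_v\to|X|$ for the natural morphism of sites. The cohomology of a locally constant sheaf is the same on $X_\et$ and on $X^\diamond_v$, by \cite[Theorem 8.3.5]{Hub96} and \cite[Propositions 14.7 and 14.8, Lemma 15.6]{Sch17}. Each point of $|X|$ has a basis of strictly affinoid neighborhoods. Thus the stalks of $R\rho_\ast$ are filtered colimits of cohomology complexes of qcqs diamonds. For a compact subset $Q$, the group $H^i(Q,-)$ is the colimit of the cohomology groups of its open neighborhoods.

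We let $V=\cO_{C^\flat}$, with maximal ideal $\fm$, and fix $\varpi\in V$ with $|\varpi^\sharp|=|p|$. On the v-site of perfectoid spaces of characteristic $p$, we have the sheaves $\cO^{++}\subset\cO^+\subset\cO$, the first one consisting of topologically nilpotent functions. Over $C^\flat$ we set $\Ob=\cO^+/\varpi$. Almost mathematics is taken with respect to $\fm$. We use the set-theoretic conventions of \cite{Sch17}.

Derived categories are regarded as stable $\infty$-categories, and tensor products are derived. When the coefficients are killed by $p$ and $\mu_p\subset k$, we fix a primitive $p$-th root of unity and omit Tate twists.

\section{A criterion for duality}

In this section we isolate the part of the argument which is common to the two theorems.

\subsection{Algebras on locally compact spaces}

Let $R$ be a commutative ring, and let $B$ be a locally compact Hausdorff space on which $R\Gamma_c$ has finite cohomological dimension. Proper base change and the projection formula hold in $D(B,R)$, cf.\ \cite{Spa88}. Let $\delta\colon B\to B\times B$ be the diagonal. Complexes of $R$-modules are also seen as constant complexes on $B$.

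Let $\cA$ be a commutative algebra in $D(B,R)$, let $N=R\Gamma_c(B,\cA)$ and let $m$ be an even integer. Suppose that we are given morphisms
\[
t\colon N[m]\to R,\qquad \gamma\colon \delta_\ast\cA\to \cA\boxtimes\cA[m].
\]
We assume that $\gamma$ is linear over $\cA\boxtimes\cA$, which acts on $\delta_\ast\cA$ through the multiplication of $\cA$. All identities are only required in the homotopy category. Set
\[
\theta=R\pr_{1!}(\gamma)\colon \cA\to\cA\otimes N[m],
\]
and write $\theta(1)$ for its composition with the unit of $\cA$. The following is a variant of the criterion of Lu and Zheng \cite{LZ22}; the use of a diagonal class to verify such criteria can be found in \cite{Zav23} and \cite{LRZ24}.

\begin{proposition}
\label{criterion}
Assume that $(\id\otimes t)\circ\theta(1)$ is the unit of $\cA$. Then for each $M\in D(R)$, the map
\[
\Phi\colon R\Gamma(B,\cA\otimes M)\to R\Hom_R(N[m],M)
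\]
defined by the multiplication and by $t$ is an isomorphism. Its inverse is $\Psi\colon\lambda\mapsto(\id\otimes\lambda)\circ\theta(1)$.
\end{proposition}

\begin{proof}
The endomorphism $(\id\otimes t)\circ\theta$ of $\cA$ is $\cA$-linear and preserves the unit. Hence
\begin{equation}
\label{eq-normalized}
(\id\otimes t)\circ\theta=\id_\cA.
\end{equation}
We evaluate $\Phi$ and $\Psi$ on morphisms from an object $W\in D(R)$.

Let $a\colon W\to\cA\otimes M$ be a morphism on $B$. To compute $\Psi\Phi(a)$, we multiply $\gamma(1)$ by $\pr_2^\ast a$, which gives a map
\[
\delta_\ast W\to \cA\boxtimes(\cA\otimes M)[m],
\]
and then apply $R\pr_{1!}$ and $t$. By linearity of $\gamma$, the displayed map is $(\gamma\otimes\id_M)\circ\delta_\ast a$. So (\ref{eq-normalized}) gives $\Psi\Phi(a)=a$.

Now let $\gamma'$ be deduced from $\gamma$ by exchanging the two factors of $B\times B$. Since $\cA$ is commutative, $\gamma'$ is again linear. Define $\theta'$ and $\Psi'$ using $\gamma'$. For $\lambda\colon N\otimes W[m]\to M$, the $\cA$-linearity of $\theta'$ gives
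\[
\Phi\Psi'(\lambda)=\lambda\circ(w\otimes\id_W),\qquad w=(t\otimes\id_N)\circ R\Gamma_c(\theta').
\]
The maps $R\Gamma_c(\theta)$ and $R\Gamma_c(\theta')$ from $N$ to $N\otimes N[m]$ are the compactly supported global sections of $\gamma$ and $\gamma'$. They therefore differ by the symmetry of $N\otimes N$. It follows that $w=(\id_N\otimes t)\circ R\Gamma_c(\theta)$, which is the identity by (\ref{eq-normalized}). Thus $\Phi$ has the left inverse $\Psi$ and the right inverse $\Psi'$.
\end{proof}

\begin{remark}
\label{criterion-almost}
If $R=V/\varpi$, all the functors used above preserve almost isomorphisms. The statement and its proof thus remain valid after inverting these, with $t$ and $\gamma$ only defined in the almost category.
\end{remark}

\subsection{Gysin maps}

Let $i\colon Z\to Y$ be a closed immersion of small v-stacks, with open complement $j$.

\begin{lemma}
\label{gysin}
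On $Y_v$, we have $Ri_\ast\F_p=\F_p/j_!\F_p$. If $Y$ lives over $C^\flat$, the map $\Ob\otimes Ri_\ast\F_p\to Ri_\ast\Ob$ is an almost isomorphism.
\end{lemma}

\begin{proof}
Let $S\to Y$ be a map from a strictly totally disconnected space. The closed generalizing subset $S_Z=S\times_YZ$ is the intersection of its quasicompact open neighborhoods. All these spaces are strictly totally disconnected \cite[Lemma 7.6]{Sch17}. So $\F_p$ has no higher cohomology on them, and its sections on $S_Z$ are the colimit of its sections on the neighborhoods. The same is almost true for $\Ob$, by \cite[Proposition 8.8]{Sch17}. In both cases the direct image is therefore concentrated in degree $0$, and it is the quotient of the sheaf by the sections which vanish near $Z$.
\end{proof}

A class in $H^n_Z(Y,\F_p)$ is thus the same thing as a morphism $Ri_\ast\F_p\to\F_p[n]$, which we call its \textit{Gysin map}. Gysin maps commute with pullback in $Y$, and they can be composed along a chain $Z'\subset Z\subset Y$. Over $C^\flat$, tensoring with $\Ob$ gives an $\Ob$-linear map $Ri_\ast\Ob\to\Ob[n]$ in the almost category.

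\subsection{Traces and the class of the diagonal}
\label{sec-traces}

We recall some results of Berkovich, which do not require the torsion to be prime to the residue characteristic. Let $f\colon X\to\mathcal{M}(k)$ be a smooth space of dimension $d$. On small \'etale sites, the functors $R^if_!$ commute with filtered colimits, and they vanish on torsion sheaves for $i>2d$ \cite[\S\S 5.2, 5.3]{Ber93}. There is a trace
\[
\mathrm{Tr}\colon R^{2d}f_!\Lambda(d)\to\Lambda,
\]
cf.\ \cite[Theorem 7.2.1]{Ber93}. It is surjective if $X$ is non-empty. It is compatible with extension of $k$, with reduction of the coefficients, and with composition of smooth morphisms, in particular with traces along \'etale maps. On the projective line it is the degree.

Assume that $\mu_p\subset k$. Let $U$ be a smooth space with an \'etale map $(x_1,\dots,x_d)\colon U\to\mathbb{A}^d$. By Kummer theory, an analytic function has a class in $H^2(-,\F_p)$ supported on its zero locus. Consider the product of the classes of the $d$ functions $\pr_2^\ast x_i-\pr_1^\ast x_i$ on $U\times_kU$. It is supported on $U\times_{\mathbb{A}^d}U$, in which the diagonal $\Delta$ is open and closed. Its component along $\Delta$ is a class
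\[
\eta\in H^{2d}_\Delta(U\times_kU,\F_p).
\]
For $y\in U(k)$, we write $\cl(y)\in H^{2d}_{\{y\}}(U,\F_p)$ for the restriction of $\eta$ to $\{y\}\times U$. Then
\begin{equation}
\label{eq-point}
\mathrm{Tr}(\cl(y))=1.
\end{equation}
Indeed, compatibility with composition reduces this to the origin of $\mathbb{A}^d$, and then to a point of $\mathbb{P}^1$.

\section{Geometric duality}

In this section we prove Theorem \ref{thm-geometric}. We fix a smooth space $f\colon X\to\Spa(C)$ of dimension $d$. Products are taken over $C$, and v-sheaves are sheaves on the v-site of affinoid perfectoid spaces over $C^\flat$.

\subsection{Cohomology with compact supports as a v-sheaf}

For an affinoid perfectoid space $S$, let $X_S=X^\diamond\times S$, and let $\rho_S\colon (X_S)_v\to|X|$ be the projection.

\begin{definition}
\label{def-shriek}
For a sheaf $\cM$ on $X^\diamond_v$, we set
\[
(Rf_!\cM)(S)=R\Gamma_c(|X|,R\rho_{S\ast}\cM)=\varinjlim_Q R\Gamma_{\rho_S^{-1}(Q)}(X_S,\cM),
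\]
where $Q$ runs through the compact subsets of $|X|$.
\end{definition}

This is a complex of v-sheaves, because the terms of the colimit are uniformly bounded below and the test objects are qcqs. We will use three properties of it.
\begin{enumerate}
\item[(a)] It commutes with filtered colimits of sheaves. This is true for $R\Gamma_c(|X|,-)$, and it is seen on stalks for $R\rho_{S\ast}$.
\item[(b)] For $U\subset X$ open, with structure map $f_U$, the assignment $U\mapsto Rf_{U!}\cM$ satisfies Mayer-Vietoris and commutes with filtered unions. Its dual is therefore a sheaf of complexes on $|X|$.
\item[(c)] If $g\colon X'\to X$ is finite \'etale, then $R(fg)_!=Rf_!\circ g_\ast$, because $|X'|\to|X|$ is proper.
\end{enumerate}
If $\cM$ is a v-sheaf over $C^\flat$, we write $Rf_!\cM$ for $Rf_!f^\ast\cM$. In the rest of this section $R=V/\varpi$.

\begin{lemma}
\label{kunneth-geometric}
If $Y$ and $Y'$ are qcqs diamonds over $C^\flat$, the cup product
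\[
R\Gamma(Y,\Ob)\otimes_R R\Gamma(Y',\Ob)\to R\Gamma(Y\times Y',\Ob)
\]
is an almost isomorphism.
\end{lemma}

\begin{proof}
Choose hypercovers $S_\bullet\to Y$ and $S'_\bullet\to Y'$ by affinoid perfectoid spaces. By \cite[Proposition 8.8]{Sch17}, the three cohomology complexes are almost computed by $\cO^+(S_\bullet)/\varpi$, by $\cO^+(S'_\bullet)/\varpi$ and by $\cO^+(S_\bullet\times S'_\bullet)/\varpi$. The third is almost the termwise tensor product of the first two. This termwise tensor product is also the derived one. Indeed, any complex of torsion-free modules over the valuation ring $V$ is K-flat, so that its reduction modulo $\varpi$ is K-flat over $R$.
\end{proof}

Set $\cA=R\rho_\ast\Ob$ and $N=R\Gamma_c(|X|,\cA)$. Applying the lemma on stalks gives almost isomorphisms
\begin{equation}
\label{eq-kunneth}
\cA\boxtimes\cA\cong R(\rho\times\rho)_\ast\Ob,\qquad \cA\otimes_R R\Gamma(S,\Ob)\cong R\rho_{S\ast}\Ob.
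\end{equation}
By the projection formula, the second one gives an almost isomorphism of v-sheaves
\begin{equation}
\label{eq-base-change}
\Ob\otimes_RN\cong Rf_!\Ob.
\end{equation}

\subsection{Extensions by $\F_p$}

Consider the v-sheaf $\cD=\cO/\cO^{++}$. The map $\varphi-1$ is bijective on $\cO^{++}$, so the Artin-Schreier sequence gives an exact sequence
\begin{equation}
\label{eq-AS}
0\to\F_p\to\cD\xrightarrow{\varphi-1}\cD\to0.
\end{equation}
We have $\cO^{++}=\fm\otimes_V\cO^+$. Hence $\cD$ is $\varpi$-divisible, it is the union of its subsheaves $\cD[\varpi^n]$, and
\begin{equation}
\label{eq-filtration}
\cD[\varpi^{n+1}]/\cD[\varpi^n]\cong\fm\otimes_V\Ob\qquad(n\geq0).
\end{equation}

\begin{proposition}
\label{ext}
For each complex $G$ of v-sheaves of $\cO^+$-modules, there is an isomorphism
\[
\RcHom_{\F_p}(G,\F_p)\cong\RcHom_{\cO^+}(G,\cD)[-1].
\]
\end{proposition}

\begin{proof}
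The boundary map $\cD\to\F_p[1]$ of (\ref{eq-AS}) corresponds by adjunction to an $\cO^+$-linear map
\[
\cD\to\RcHom_{\F_p}(\cO^+,\F_p)[1].
\]
By adjunction again, it suffices to show that this map is an isomorphism. It sends the class of $a\in\cO$ to the pullback of the Artin-Schreier extension along $a\colon\cO^+\to\cO$.

Building on Breen's theorem, Ansch\"utz and Le Bras prove in \cite[Corollary 3.4]{AL21} that $\RcHom_{\F_p}(\cO^+,\cO)$ is concentrated in degree $0$. It is the sheaf $\cO\langle F^{\pm1}\rangle$ of the maps $x\mapsto\sum_{n\in\Z}a_nx^{p^n}$, where $a_n\to0$ as $|n|\to\infty$. Composition with $\varphi-1$ is injective on this sheaf. By \cite[Lemma 3.9]{AL21} and its proof, sending $a$ to $x\mapsto ax$ identifies the cokernel with $\cO/\cO^{++}$. This is the desired statement.
\end{proof}

\subsection{The local statement}

Let $h\colon\mathbb{P}^d\to\Spa(C)$ be the projection. For a v-sheaf of $\Lambda$-modules $\cM$, the powers of the hyperplane class define a map
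\[
\bigoplus_{i=0}^d\cM(-i)[-2i]\to Rh_\ast\cM.
\]
It is an almost isomorphism for $\cM=\Ob$, by the primitive comparison theorem \cite[Theorem 5.1]{Sch13} and Lemma \ref{kunneth-geometric}. It is thus an isomorphism for $\fm\otimes_V\Ob$. By (\ref{eq-filtration}) and (\ref{eq-AS}), it is then an isomorphism for $\cD$, for $\F_p$, and finally for all finite $\Lambda$-modules.

A \textit{chart} of $X$ is a finite \'etale map $g\colon W\to W'$ from an open subset of $X$ to an open subset of $\mathbb{A}^d$. The sources of the charts cover $X$. We call an open subset $U$ \textit{small} if it lies in the source of a chart $g$. We then define
\[
\tr_g\colon Rf_{U!}\cM(d)[2d]\to\cM
\]
by extending by zero to $W$, taking the trace along $g$, extending by zero to $\mathbb{P}^d$, and projecting to the last summand. Here $\cM$ is a finite $\Lambda$-module, or $\Ob$ in the almost category. The map $\tr_g$ is natural in $\cM$, and for $\cM=\Lambda$ it induces Berkovich's trace on $C$-points.

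\begin{proposition}
\label{local-geometric}
Let $U$ be small, and let $P=Rf_{U!}\F_p[2d]$. The map
\[
\Phi_v\colon Rf_{U\ast}\F_p\to\RcHom_{\F_p}(P,\F_p)
\]
defined by $\tr_g$ is an isomorphism.
\end{proposition}

\begin{proof}
We write $f$ for $f_U$, and use $\cA$ and $N$ for the objects attached to $U$.

\textit{Step 1: a left inverse.} Let $S\to U^\diamond$ be a map from an affinoid perfectoid space. Its image in $|U|$ is compact, so the cohomology of $S\times U^\diamond$ with supports in the graph maps to $(Rf_!\F_p)(S)$. Passing to the limit over $S$, we see that the class $\eta$ of \S\ref{sec-traces} defines a section of $P$ over $U^\diamond$. We regard it as a morphism
\[
\xi\colon\F_p[U^\diamond]\to P
\]
from the free sheaf on $U^\diamond$. The locally constant function $\tr_g(\xi)$ on $U$ is equal to $1$, since it takes this value on $U(C)$ by (\ref{eq-point}). Composition with $\xi$ is a map
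\[
\Psi_v\colon\RcHom_{\F_p}(P,\F_p)\to\RcHom_{\F_p}(\F_p[U^\diamond],\F_p)=Rf_\ast\F_p.
\]
For $a\in H^i(U_S,\F_p)$, the class $\Psi_v\Phi_v(a)$ is the trace along the second factor of $\eta\cup\pr_2^\ast a$. As $\eta$ is supported on the diagonal, Lemma \ref{gysin} shows that this product equals $\eta\cup\pr_1^\ast a$. Hence $\Psi_v\Phi_v(a)=a\cdot\tr_g(\xi)=a$. It is therefore enough to prove that $\Psi_v$ is an isomorphism.

For a v-sheaf of $\F_p$-vector spaces $\cM$, let $G(\cM)$ be the cone of the composition
\[
\F_p[U^\diamond]\otimes\cM\xrightarrow{\xi}P\otimes\cM\to Rf_!\cM[2d].
\]
The functor $G$ sends short exact sequences to triangles, commutes with filtered colimits by (a), and preserves module structures over $\cO^+$ and $\Ob$. We have to show that $\RcHom_{\F_p}(G(\F_p),\F_p)=0$.

\textit{Step 2: $\RcHom_{\Ob}(G(\Ob),\Ob)$ is almost zero.} Take the $\Ob$-linear Gysin map of $\eta$ and push it forward to $|U|\times|U|$. By (\ref{eq-kunneth}), this gives an $\cA\boxtimes\cA$-linear map
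\[
\gamma\colon\delta_\ast\cA\to\cA\boxtimes\cA[2d]
\]
in the almost category. Evaluating $\tr_g$ on $C$ gives $t\colon N[2d]\to R$.

Under (\ref{eq-base-change}), the trace on $Rf_!\Ob[2d]$ is $\id\otimes t$, since it is $\Ob$-linear. Moreover $\theta(1)$ and $\xi$ define the same section of $Rf_!\Ob[2d]$ over $U^\diamond$, namely the image of $\eta$. Since $\tr_g(\xi)=1$, the hypothesis of Proposition \ref{criterion} holds, in the form of Remark \ref{criterion-almost}.

Now let $S$ be affinoid perfectoid and $M=R\Gamma(S,\Ob)$. By (\ref{eq-base-change}) and (\ref{eq-kunneth}), the sections over $S$ of the map
\[
\RcHom_{\Ob}(Rf_!\Ob[2d],\Ob)\to Rf_\ast\Ob
\]
induced by $\xi$ are almost identified with
\[
R\Hom_R(N[2d],M)\to R\Gamma(|U|,\cA\otimes_RM),\qquad\lambda\mapsto(\id\otimes\lambda)\circ\theta(1).
\]
This is the map $\Psi$ of Proposition \ref{criterion}. It is an almost isomorphism, which proves the claim.

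\textit{Step 3: from $\Ob$ to $\F_p$.} By (\ref{eq-AS}), it suffices to prove that $\RcHom_{\F_p}(G(\cD),\F_p)$ vanishes. By (\ref{eq-filtration}), $G(\cD)$ is a colimit of successive extensions of copies of $\fm\otimes_VG(\Ob)$. So it suffices to treat this last complex. Since $\RcHom_{\cO^+}(\Ob,\cD)=\cD[\varpi]\cong\fm\otimes_V\Ob$, Proposition \ref{ext} gives
\begin{align*}
\RcHom_{\F_p}(\fm\otimes_VG(\Ob),\F_p)[1]&\cong\RcHom_{\cO^+}(\fm\otimes_VG(\Ob),\cD)\\
&\cong R\Hom_V\big(\fm,\RcHom_{\Ob}(G(\Ob),\fm\otimes_V\Ob)\big).
\end{align*}
The inner complex is almost zero by Step 2. The functor $R\Hom_V(\fm,-)$ sends almost zero complexes to zero, and this finishes the proof.
\end{proof}

\subsection{The global statement}

\begin{proof}[Proof of Theorem \ref{thm-geometric}]
The ring $\Lambda$ is self-injective. So $L\mapsto L^\vee$ is exact, and $\RcHom_\Lambda(G,\Lambda)=\RcHom_{\F_p}(G,p^{r-1}\Lambda)$ for a complex $G$ of $\F_p$-vector spaces. By d\'evissage, Proposition \ref{local-geometric} thus gives the duality on small open subsets, for constant $L$ and for the trace $\tr_g$.

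We now glue the traces. By (b),
\[
\mathcal{K}(U)=R\Hom_\Lambda(Rf_{U!}\Lambda(d)[2d],\Lambda)
\]
is a sheaf of complexes on $|X|$. On a small $U$ it is isomorphic to $R\Gamma(U,\Lambda)$, with $\tr_g$ corresponding to $1$. Hence $\mathcal{K}(U)$ is concentrated in degrees $\geq0$ for all $U$, and $U\mapsto H^0(\mathcal{K}(U))$ is a sheaf. Locally, each section of this sheaf is a constant multiple of some $\tr_g$. As Berkovich's trace is surjective, a section is determined by the linear form which it induces on $H^{2d}_c(U,\Lambda(d))$. The $\tr_g$ therefore agree on overlaps. This proves the existence and the uniqueness of $\tr$. Uniqueness also shows that $\tr$ is compatible with traces along finite \'etale maps.

By (b), the duality is local on $|X|$, so it holds for $L=\F_p$ on every $X$. For a general $L$, we may assume that $X$ is connected. Choose a finite Galois cover trivializing $L$, and let $\pi\colon X'\to X$ be its quotient by a Sylow $p$-subgroup. Then $\pi^\ast L$ is a successive extension of copies of $\F_p$, so the duality holds for it. By (c), it holds for $\pi_\ast\pi^\ast L$. Since the degree of $\pi$ is prime to $p$, this sheaf has $L$ as a direct summand.
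\end{proof}

\begin{remark}
On $C$-points, the theorem reads
\[
H^i(X,L^\vee(d))\cong\Ext_\Lambda^{i-2d}(Rf_!L,\Lambda).
\]
If $Rf_!L$ is a constant complex, the right-hand side is the linear dual of $H^{2d-i}_c(X,L)$. This is the case when $X$ is proper, by the argument given above for $\mathbb{P}^d$, and one recovers the theorem of Gabber, Zavyalov and Mann.
\end{remark}

\section{Arithmetic duality}

In this section we prove Theorem \ref{thm-arithmetic}, independently of the previous section. We fix a finite extension $K$ of $\Q_p$, and take $C$ to be its completed algebraic closure. Unadorned products of diamonds are now over $\F_p$.

\subsection{A K\"unneth formula}

For locally spatial diamonds $Y$ and $Y'$, we set
\[
T(Y,Y')=[(Y\times Y')/(\varphi_Y\times\id)^\Z].
\]
This is a small v-stack, functorial in both arguments. The functor $W\mapsto T(W,Y')$ on $Y_\et$ preserves finite limits and covers. It thus defines a morphism of topoi $p_1\colon T(Y,Y')_v\to Y_\et$. We also have the projection $p_2\colon T(Y,Y')\to Y'$. The diagonal of $Y$ gives a map $Y\to T(Y,Y)$, whose compositions with $p_1$ and $p_2$ both induce the identity of $Y_\et$.

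The next result is a cohomological form of Drinfeld's lemma for diamonds; compare \cite[Lecture 16]{SW20}, \cite{Ked18}, \cite{CKZ21} and \cite[\S IV.7]{FS21}.

\begin{proposition}
\label{kunneth-arithmetic}
If $Y$ and $Y'$ are spatial, the map
\[
p_1^\ast\cup p_2^\ast\colon R\Gamma(Y,\F_p)\otimes_{\F_p}R\Gamma(Y',\F_p)\to R\Gamma(T(Y,Y'),\F_p)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
Both sides satisfy descent for v-hypercovers in each variable. For the left-hand side, this uses that all the complexes are in degrees $\geq0$. So we may assume that $Y=S$ and $Y'=S'=\Spa(A,A^+)$ are strictly totally disconnected.

A pseudo-uniformizer makes $A$ a Banach algebra over $E=\F_p((z))$. By \cite[Proposition II.1.17]{FS21}, we have
\[
T(S,S')=X_{S,E}^\diamond\times_{\Spd(E)}S',
\]
where $X_{S,E}$ is the relative Fargues-Fontaine curve. This curve is covered by two affinoid annuli with affinoid intersection. These three affinoids become affinoid perfectoid over the completed perfection of $E$ \cite[\S II.1]{FS21}. Let $\check{C}^0\to\check{C}^1$ be the \v{C}ech complex of the structure sheaf for this cover. By \cite[Proposition II.2.5 (ii)]{FS21}, the cohomology of the structure sheaf of $X_{S,E}$ is the pro-\'etale cohomology of $S$ with coefficients in $\underline{E}$. We thus get an exact sequence of $E$-Banach spaces
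\[
0\to\mathrm{Cont}(\pi_0S,E)\to\check{C}^0\to\check{C}^1\to0.
\]
It splits, because $E$ is discretely valued. So it stays exact after applying $-\widehat{\otimes}_EA$.

The complex $\check{C}^\bullet\widehat{\otimes}_EA$ is the \v{C}ech complex of an affinoid perfectoid cover of $T(S,S')$. It therefore computes the v-cohomology of $\cO$, and we find
\[
R\Gamma(T(S,S'),\cO)=\mathrm{Cont}(\pi_0S,A).
\]
In other words, the map $T(S,S')\to\underline{\pi_0S}\times S'$ is an isomorphism on the cohomology of $\cO$. By the Artin-Schreier sequence, it is an isomorphism on the cohomology of $\F_p$. The $\F_p$-cohomology of the target is $\mathrm{Cont}(\pi_0S\times\pi_0S',\F_p)$ in degree $0$, as desired.
\end{proof}

\subsection{The diagonal of $\Spd(K)$}

In this subsection we assume that $\mu_p\subset K$. Let $\F_q$ be the residue field of $K$, and let $T_K=T(\Spd(K),\Spd(K))$. The partial Frobenius permutes transitively the copies of $\Spd(K)\times_{\F_q}\Spd(K)$ which make up $\Spd(K)\times\Spd(K)$. Hence
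\[
T_K=\Div^1\times_{\F_q}\Spd(K),
\]
where $\Div^1=\Spd(K)/\varphi_q^\Z$ is the moduli space of degree one Cartier divisors on the Fargues-Fontaine curve for $K$ \cite[Definition II.1.19]{FS21}. The diagonal $\Delta_K\colon\Spd(K)\to T_K$ is the graph of the quotient map. It is a closed immersion, as $\Div^1$ is separated \cite[Proposition II.1.21]{FS21}.

An $S$-point of $T_K$ consists of a divisor $D\subset X_{S,K}$ and of an untilt $S^\sharp$ over $K$, which maps to $X_{S,K}$. Pull back $\cO(D)$ and its canonical section to $S^\sharp$. This gives a line bundle on $T_K$, for the untilted structure sheaf, which is trivialized outside $\Delta_K$. Kummer theory attaches to it a class
\[
\kappa\in H^2_{\Delta_K}(T_K,\F_p).
\]
The geometric point $\Spd(C)\to\Spd(K)$ of the first factor gives a map from $T(\Spd(C),\Spd(K))=X_{C^\flat,K}^\diamond$ to $T_K$.

\begin{lemma}
\label{kappa}
The image of $\kappa$ in $H^2(X_{C^\flat,K},\F_p)$ is the pullback of a non-zero class $b\in H^2(K,\F_p)$.
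\end{lemma}

\begin{proof}
By Proposition \ref{kunneth-arithmetic}, pullback identifies the two groups. By construction, the image of $\kappa$ is the first Chern class of a line bundle of degree one. If this class vanished, the Kummer sequence would make the line bundle a $p$-th power on the \'etale site. It would then be a $p$-th power on the analytic site \cite[Theorem 8.2.22]{KL15}. This is impossible, since degrees of line bundles on the curve are integers.
\end{proof}

The relation between this Chern class and local duality is due to Fargues \cite{Far20}. We only need the non-vanishing.

\subsection{Verdier duality}

Let $X$ be a smooth space of dimension $d$ over $K$, and set $m=2d+2$. By \S\ref{sec-traces} and the Leray spectral sequence, $R\Gamma_c(X,-)$ has cohomological dimension at most $m$ and commutes with direct sums. Berkovich's trace and the invariant of local class field theory give
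\[
t_X\colon H^m_c(X,\Lambda(d+1))=H^2(K,H^{2d}_c(X_C,\Lambda(d+1)))\to H^2(K,\Lambda(1))\cong\Lambda.
\]
The functor $H^m_c$ is right exact. So $t_X$ extends to maps $R\Gamma_c(X,M(d+1))[m]\to M$, which are natural in the $\Lambda$-module $M$. They are compatible with traces along \'etale maps. If $X$ lives over a finite extension $K'$ of $K$, they are the same for $K$ and for $K'$, because corestriction preserves invariants.

Free $\Lambda$-modules are injective, so the following contains Theorem \ref{thm-arithmetic} (1).

\begin{theorem}
\label{verdier}
For each $\cF\in D(X_\et,\Lambda)$ and each free $\Lambda$-module $M$, the trace induces an isomorphism
\[
R\Hom_X(\cF,M(d+1)[m])\cong R\Hom_\Lambda(R\Gamma_c(X,\cF),M).
\]
\end{theorem}

\begin{proof}
Call an \'etale map $j\colon U\to X$ \textit{elementary} if $U$ is connected and separated, and if there is a finite extension $K'\supset\mu_p$ of $K$ such that $U$ has an \'etale map to $\mathbb{A}^d_{K'}$ and a $K'$-rational point.

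Every object of $X_\et$ is covered by elementary ones. To see this, start with a connected separated $U_0$ which is \'etale over $\mathbb{A}^d_K$. Choose a classical point of $U_0$, and a finite Galois extension $K'$ containing its residue field and $\mu_p$. Each component of $(U_0)_{K'}$ surjects onto $U_0$, and is thus elementary.

Both sides of the theorem send colimits in $\cF$ to limits. It is therefore enough to treat $\cF=j_!\Lambda$ with $j$ elementary, and by d\'evissage $\cF=j_!\F_p$. We may replace $K$ by $K'$. Set $B=|U|$, $\cA=R\rho_\ast\F_p$ and $N=R\Gamma_c(U,\F_p)$, and let $t\colon N[m]\to\F_p$ be the trace. The map to be studied is then
\[
\Phi\colon R\Gamma(B,\cA\otimes M')\to R\Hom_{\F_p}(N[m],M'),
\]
where $M'$ is the $p$-torsion of $M$. We will apply Proposition \ref{criterion}.

Let $T=T(U^\diamond,U^\diamond)$, with its morphism $\tau\colon T_v\to B\times B$. Applying Proposition \ref{kunneth-arithmetic} to affinoid neighborhoods, we see on stalks that
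\[
\cA\boxtimes\cA\cong R\tau_\ast\F_p.
\]
The inverse image of $\Delta_K$ under $T\to T_K$ is $(U\times_KU)^\diamond$. So we have closed immersions
\[
U^\diamond\subset(U\times_KU)^\diamond\subset T.
\]
The first one carries the class $\eta$ of degree $2d$, and the second one carries the pullback of $\kappa$. We compose their Gysin maps and apply $R\tau_\ast$. This gives a map
\[
\gamma\colon\delta_\ast\cA\to\cA\boxtimes\cA[m],
\]
which is linear over $R\tau_\ast\F_p$. Since $p_1$ and $p_2$ restrict to the identity on $U^\diamond$, this algebra acts on $\delta_\ast\cA$ through the multiplication of $\cA$, as required.

It remains to show that the constant $u=(\id\otimes t)\circ\theta(1)\in H^0(U,\F_p)=\F_p$ is non-zero, for we can then replace $\gamma$ by $u^{-1}\gamma$. Choose $y\in U(K)$, and a geometric point $\Spd(C)\to U^\diamond$ above it. We compute $u$ by pulling back to
\[
T_y=T(\Spd(C),U^\diamond)=X_{C^\flat,K}^\diamond\times_{\Spd(K)}U^\diamond.
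\]
By Proposition \ref{kunneth-arithmetic}, $p_2^\ast$ identifies $N$ with the cohomology of $T_y$ with supports compact in $B$. The value of $\theta(1)$ at our geometric point is the pullback to $T_y$ of the composed class.

The inverse image of $(U\times_KU)^\diamond$ in $T_y$ is $U_C^\diamond$. On it, $\eta$ becomes the restriction of $p_2^\ast\cl(y)$. The composed class is therefore the cup product of $p_2^\ast\cl(y)$ with the pullback of $\kappa$. By Lemma \ref{kappa}, this product is $p_2^\ast(\cl(y)\cup b)$. Using (\ref{eq-point}), we get
\[
u=t(\cl(y)\cup b)=\mathrm{inv}(b)\neq0.\qedhere
\]
\end{proof}

\subsection{Finiteness and relative duality}

\begin{proof}[Proof of Theorem \ref{thm-arithmetic} (2)]
Set $L'=L^\vee(d+1)$ and $H=H^{m-i}_c(X,L')$. For a free module $M=\Lambda^{\oplus I}$, we have $\RcHom(L',M(d+1))=L^{\oplus I}$. Theorem \ref{verdier} thus gives isomorphisms
\[
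H^i(X,L^{\oplus I})\cong\Hom(H,M),
\]
which are natural in $M$. In particular, $H^i(X,L)$ is the dual of the discrete group $H$.

Choose an embedding of $H$ in a free module $M$, and let $\alpha\in H^i(X,L^{\oplus I})$ be the corresponding class. Each linear form on $H$ extends to a linear form $\lambda$ on $M$. So each element of $H^i(X,L)$ is of the form $\lambda(\alpha)$. As $Q$ is compact, $H^i(Q,-)$ commutes with direct sums, and $\alpha|_Q$ has only finitely many non-zero components. They generate a finite group containing the image of $H^i(X,L)$.

Finally, $H$ is the colimit of the groups $H^{m-i}_c(U,L')$, for $U$ open and relatively compact. The map from such a group to $H$ is dual to the restriction $H^i(X,L)\to H^i(U,L)$, so it has finite image. These images are thus cofinal among the finite subgroups of $H$. Hence the kernels of the restriction maps define the profinite topology on the dual of $H$.
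\end{proof}

We also obtain a relative duality on small \'etale sites. The morphism is not assumed to be proper or smooth, and the sheaves are not assumed to be constructible.

\begin{corollary}
\label{relative}
Let $f\colon X\to Y$ be a morphism of smooth spaces over $K$, and let $c=\dim X-\dim Y$. There is a trace $Rf_!\Lambda(c)[2c]\to\Lambda$ on $Y_\et$ which induces, for all $\cF\in D(X_\et,\Lambda)$, an isomorphism
\[
Rf_\ast\RcHom(\cF,\Lambda(c)[2c])\cong\RcHom(Rf_!\cF,\Lambda).
\]
\end{corollary}

\begin{proof}
Write $\omega_X=\Lambda(\dim X+1)[2\dim X+2]$, and similarly for $Y$. We have $R\Gamma_c(X,-)=R\Gamma_c(Y,Rf_!-)$. By Theorem \ref{verdier} for $Y$, there is a unique map $Rf_!\omega_X\to\omega_Y$ carrying $t_Y$ to $t_X$. It has the same property after \'etale base change on $Y$, since the absolute traces are compatible with \'etale maps.

Let $W\to Y$ be \'etale, with $W$ separated. By Theorem \ref{verdier}, the sections over $W$ of $Rf_\ast\RcHom(\cF,\omega_X)$ and of $\RcHom(Rf_!\cF,\omega_Y)$ are compatibly identified with the dual of $R\Gamma_c(X\times_YW,\cF)$. Twisting and shifting gives the statement.
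\end{proof}

\section{Examples}

We end by spelling out the results in some concrete cases.

\subsection{The case of the open unit disc}

Let $\mathbb{D}$ be the open unit disc over $K$, with coordinate $z$. Its Picard group is trivial, and its group of units is $K^\times\times(1+z\cO_K[[z]])$. Hence
\[
H^1(\mathbb{D},\mu_p)=K^\times/p\times(1+z\cO_K[[z]])/p.
\]
This is an infinite profinite group, and Theorem \ref{thm-arithmetic} says that its Pontryagin dual is $H^3_c(\mathbb{D},\mu_p)$. The finiteness statement can be seen directly here: on a fixed closed subdisc, all elements of $1+z^n\cO_K[[z]]$ are $p$-th powers once $n$ is large.

Over $C$, we saw in the introduction that $H^1(\mathbb{D}_C,\mu_p)\neq0$ and $H^1_c(\mathbb{D}_C,\F_p)=0$. Theorem \ref{thm-geometric} recovers the first group from higher Ext-groups of v-sheaves.

The same example shows that the target $\Lambda$ in Corollary \ref{relative} cannot be replaced by an arbitrary sheaf. Take $r=1$, $Y=\mathcal{M}(K)$, and the Galois module of continuous functions $\mathrm{Gal}(\overline{K}/K)\to\F_p$ as the target. The resulting statement would be the naive duality for $\mathbb{D}_C$, which is false.

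\subsection{The case of affinoid spaces}

Let $Z$ be any strictly $K$-affinoid space, possibly singular. A presentation of its algebra realizes it as a compact subset of some $\mathbb{A}^n_K$. Its cohomology is the same in both senses \cite[\S 4.3]{Ber93}. We apply Theorem \ref{thm-arithmetic} to the quotient of $\Lambda$ by the extension by zero of its restriction to $\mathbb{A}^n_K\setminus Z$. This gives
\[
\Hom(H^i(Z,\Lambda),\Lambda)\cong H_Z^{2n+2-i}(\mathbb{A}^n_K,\Lambda(n+1)).
\]
The roles of the two groups are now reversed: the cohomology is discrete, and the cohomology with supports is profinite.

\subsection{The case of the Drinfeld tower}

Let $X$ be a smooth space over $K$, and let $G$ be a locally profinite group of automorphisms of $X$. Assume that the action is continuous, in the sense that it comes from a map $\underline{G}\times X^\diamond\to X^\diamond$. Let $G_0\subset G$ be a compact open subgroup. A compactly supported class on $X$ pulls back under the action to a compactly supported class on $\underline{G_0}\times X^\diamond$. By \cite[Proposition 14.9]{Sch17}, applied on stalks over $|X|$, such a class is a locally constant function from $G_0$ to the compactly supported cohomology of $X$. So $G$ acts smoothly on the latter.

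Theorem \ref{thm-arithmetic} now shows that $H^i(X,\Lambda)$ is the Pontryagin dual of the smooth representation $H^{2d+2-i}_c(X,\Lambda(d+1))$. This applies, for any $p$-adic field $F$, any $d$ and any $i$, to a $\mathrm{GL}_{d+1}(F)$-equivariant model of a covering in the Drinfeld tower over a finite extension of $F$. For $d=1$, these representations were studied in much greater depth by Colmez, Dospinescu and Nizio\l{} \cite{CDN22}, using nearby cycles.

\begin{thebibliography}{99}

\bibitem{AL21}
J.~Ansch\"utz and A.-C.~Le Bras.
\newblock A Fourier transform for Banach-Colmez spaces.
\newblock arXiv:2111.11116.

\bibitem{ALM24}
J.~Ansch\"utz, A.-C.~Le Bras and L.~Mann.
\newblock A 6-functor formalism for solid quasi-coherent sheaves on the Fargues-Fontaine curve.
\newblock arXiv:2412.20968.

\bibitem{Ber90}
V.~Berkovich.
\newblock {\em Spectral theory and analytic geometry over non-Archimedean fields}.
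\newblock American Mathematical Society, 1990.

\bibitem{Ber93}
V.~Berkovich.
\newblock \'Etale cohomology for non-Archimedean analytic spaces.
\newblock {\em Publ. Math. IH\'ES}, 78:5--161, 1993.

\bibitem{Bre81}
L.~Breen.
\newblock Extensions du groupe additif sur le site parfait.
\newblock In {\em Surfaces alg\'ebriques}, pages 238--262. Springer, 1981.

\bibitem{CKZ21}
A.~Carter, K.~Kedlaya and G.~Z\'abr\'adi.
\newblock Drinfeld's lemma for perfectoid spaces and overconvergence of multivariate $(\varphi,\Gamma)$-modules.
\newblock {\em Doc. Math.}, 26, 2021.

\bibitem{CDN22}
P.~Colmez, G.~Dospinescu and W.~Nizio\l.
\newblock Factorisation de la cohomologie \'etale $p$-adique de la tour de Drinfeld.
\newblock arXiv:2204.11214.

\bibitem{CGN23}
P.~Colmez, S.~Gilles and W.~Nizio\l.
\newblock Arithmetic duality for $p$-adic pro-\'etale cohomology of analytic curves.
\newblock arXiv:2308.07712.

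\bibitem{CGN24}
P.~Colmez, S.~Gilles and W.~Nizio\l.
\newblock Duality for $p$-adic geometric pro-\'etale cohomology.
\newblock arXiv:2411.12163.

\bibitem{Far20}
L.~Fargues.
\newblock $G$-torseurs en th\'eorie de Hodge $p$-adique.
\newblock {\em Compos. Math.}, 156, 2020.

\bibitem{FS21}
L.~Fargues and P.~Scholze.
\newblock Geometrization of the local Langlands correspondence.
\newblock arXiv:2102.13459.

\bibitem{Hub96}
R.~Huber.
\newblock {\em \'Etale cohomology of rigid analytic varieties and adic spaces}.
\newblock Vieweg, 1996.

\bibitem{Ked18}
K.~Kedlaya.
\newblock Simple connectivity of Fargues-Fontaine curves.
\newblock arXiv:1806.11528.

\bibitem{KL15}
K.~Kedlaya and R.~Liu.
\newblock Relative $p$-adic Hodge theory: foundations.
\newblock {\em Ast\'erisque}, 371, 2015.

\bibitem{LNRZ26}
S.~Li, W.~Nizio\l, E.~Reinecke and B.~Zavyalov.
\newblock Poincar\'e duality for pro-\'etale $\mathbf{Q}_p$-local systems.
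\newblock arXiv:2609.12110.

\bibitem{LRZ24}
S.~Li, E.~Reinecke and B.~Zavyalov.
\newblock Relative Poincar\'e duality in nonarchimedean geometry.
\newblock arXiv:2410.08200.

\bibitem{Li24}
Z.~Li.
\newblock Duality for arithmetic $p$-adic pro-\'etale cohomology of analytic spaces.
\newblock arXiv:2412.11786.

\bibitem{LZ22}
Q.~Lu and W.~Zheng.
\newblock Categorical traces and a relative Lefschetz-Verdier formula.
\newblock {\em Forum Math. Sigma}, 10, 2022.

\bibitem{Man22}
L.~Mann.
\newblock A $p$-adic 6-functor formalism in rigid-analytic geometry.
\newblock arXiv:2206.02022.

\bibitem{Mil76}
J.~Milne.
\newblock Duality in the flat cohomology of a surface.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 9:171--201, 1976.

\bibitem{PY25}
G.~Pignon-Ywanne.
\newblock Mod $p$ Poincar\'e duality for $p$-adic period domains.
\newblock arXiv:2512.25029.

\bibitem{Sch13}
P.~Scholze.
\newblock $p$-adic Hodge theory for rigid-analytic varieties.
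\newblock {\em Forum Math. Pi}, 1, 2013.

\bibitem{Sch17}
P.~Scholze.
\newblock \'Etale cohomology of diamonds.
\newblock arXiv:1709.07343.

\bibitem{SW20}
P.~Scholze and J.~Weinstein.
\newblock {\em Berkeley lectures on $p$-adic geometry}.
\newblock Princeton University Press, 2020.

\bibitem{Spa88}
N.~Spaltenstein.
\newblock Resolutions of unbounded complexes.
\newblock {\em Compos. Math.}, 65:121--154, 1988.

\bibitem{Zav21}
B.~Zavyalov.
\newblock Mod-$p$ Poincar\'e duality in $p$-adic analytic geometry.
\newblock arXiv:2111.01830.

\bibitem{Zav23}
B.~Zavyalov.
\newblock Poincar\'e duality in abstract 6-functor formalisms.
\newblock arXiv:2301.03821.

\end{thebibliography}

\end{document}
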